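\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\id}{\operatorname{id}}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
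\newtheorem{example}[thm]{Example}

\begin{document}

\title[Expansive models for Smale spaces]{Smale spaces: non-Hausdorff expansive models, Cuntz--Pimsner algebras, and the range of the invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Deeley, Ery\"uzl\"u, Goffeng and Yashinski described the stable algebra and the stable Ruelle algebra of a Smale space with totally disconnected stable sets in terms of an expansive local homeomorphism of a non-Hausdorff space. We obtain such a description for every irreducible Smale space. The space has dimension at most two, and the map is twisted by a line bundle, which is trivial when $K_0$ of the stable algebra is torsion-free. We also determine which $C^*$-algebras are stable algebras of mixing Smale spaces. Each of them comes from an expansive local homeomorphism of a compact metric space of dimension at most three. The zero-dimensional case of the construction proves the Generalized Spectral Conjecture of Boyle and Handelman over the integers.
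\end{abstract}

\maketitle

\section*{Introduction}

By a theorem of Wieler \cite{Wie}, an irreducible Smale space whose stable sets are totally disconnected is the inverse limit of a self-map of a compact metric space. Deeley and Yashinski \cite{DY} deduced that its stable algebra is a stationary inductive limit of a Fell algebra. The spectrum $\tilde Y$ of this Fell algebra is compact and locally Hausdorff, and it carries a surjective local homeomorphism $\tilde g$. Deeley, Ery\"uzl\"u, Goffeng and Yashinski showed that $\tilde g$ is forward orbit expansive, that its Cuntz--Pimsner algebra is the stable Ruelle algebra, and that its wrong way map $\tilde g_!$ computes the $K$-theory of both Ruelle algebras \cite[Theorem 3.10, Corollary 5.3, Subsection 6.3]{DEGY}. Local homeomorphisms of Hausdorff spaces had been treated in \cite{DGMW}.

Much less is known without the assumption on the stable sets. In the mixing case the stable algebra is classified by its Elliott invariant \cite{DS,DGY}, and Proietti and Yamashita \cite{PY} proved that its $K$-groups have finite rank. In the other direction, Putnam's binary factors \cite{PutB} realize certain pairs of torsion-free groups as $K$-groups.

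The present paper removes the assumption. A surjective local homeomorphism $\tilde g$ of $\tilde Y$ and a line bundle $L$ on $\tilde Y$ define a correspondence $E$ over the stable Fell algebra $A=C^*(\tilde Y)$. It acts on $K$-theory by $\xi\mapsto\tilde g_!(\xi\otimes L)$, and it comes from an endomorphism $\beta$ of $A$; see Subsection \ref{sub:spans}. For trivial $L$ this is the construction used in \cite{DEGY}.

\begin{mainthm}\label{A}
Let $(X,\varphi)$ be an infinite irreducible Smale space with stable algebra $S$ and unstable algebra $U$, and let $\alpha$ be the induced automorphism of $S$. There are a compact, locally Hausdorff space $\tilde Y$ of dimension at most two, a forward orbit expansive, surjective local homeomorphism $\tilde g$ of $\tilde Y$, and a line bundle $L$ on $\tilde Y$ with the following properties.
\begin{enumerate}
\item There is an isomorphism $S\cong\varinjlim(A,\beta)$ that intertwines $\alpha$ and $\beta$ on $K$-theory. The two $\Z$-algebras are $KK^\Z$-equivalent.
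\item The stable Ruelle algebra $S\rtimes\Z$ is isomorphic to the Cuntz--Pimsner algebra $O_E$.
\item There are six term exact sequences
\begin{gather*}
\cdots\to K^i(\tilde Y)\xrightarrow{1-[E]}K^i(\tilde Y)\to K_i(S\rtimes\Z)\to K^{i+1}(\tilde Y)\to\cdots,\\
\cdots\to K_i(\tilde Y)\xrightarrow{1-[E]}K_i(\tilde Y)\to K_i(U\rtimes\Z)\to K_{i+1}(\tilde Y)\to\cdots.
\end{gather*}
\end{enumerate}
If $K_0(S)$ is torsion-free, then $L$ can be taken trivial and $\tilde Y$ of dimension at most one.
\end{mainthm}

For the stable algebra alone, neither the line bundle nor a non-Hausdorff space is needed, and we can say exactly which algebras occur. The class $\mathcal C$ of classifiable algebras with one trace and the notion of a Perron automorphism are defined in Section \ref{sec:prelim}.

\begin{mainthm}\label{B}
For a $C^*$-algebra $B$ the following are equivalent.
\begin{enumerate}
\item $B$ is isomorphic to the stable algebra of an infinite mixing Smale space.
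\item $B$ is isomorphic to the stable algebra of the solenoid of a mixing, forward expansive, surjective local homeomorphism of an infinite compact metric space of dimension at most three.
\item $B\in\mathcal C$, and $K_*(B)$ has a Perron automorphism that multiplies the trace by its Perron value.
\end{enumerate}
The number three cannot be lowered.
\end{mainthm}

The proofs combine the following three ingredients.\\

\emph{An asymptotic duality between $S$ and $U$.} In Section \ref{sec:K} we show that $K_*(S)$ is a stationary limit of a finitely generated group, that the trace accounts for the only dominant eigenvalue of $\alpha_*$, and that $\alpha_*$ satisfies a Lefschetz formula. The last statement is the $K$-theoretic counterpart of Putnam's formula in homology \cite{PutH}. The operators used are those of Kaminker, Putnam and Whittaker \cite{KPW}.\\

\emph{Contracting correspondences between non-Hausdorff complexes.} In Section \ref{sec:dyn} we obtain $(\tilde Y,\tilde g)$ as a path space. For Hausdorff spaces this is familiar from topological graphs \cite{Kat} and from the models of expanding maps in \cite{IS,Nek}. In Section \ref{sec:flex} we show that contracting correspondences realize every $KK$-class, up to a multiple of a fixed class of rank one.\\

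\emph{Positivity through power series.} The rank one errors are removed in Sections \ref{sec:series} and \ref{sec:real}. The idea of factoring a zeta function into series with controlled signs is due to Kim, Ormes and Roush \cite{KOR}, and our handling of loops follows \cite{BBG}. We return from series to polynomials by forbidding non-overlapping words, as in the simplest case of the cluster method \cite{GJ}. For finite sets this proves the Generalized Spectral Conjecture \cite{BH,BS} over $\Z$ (Corollary \ref{GSC}). That conjecture was known for matrices with integer eigenvalues \cite{BH}, while \cite{KOR} realizes the nonzero spectrum without control of the shift equivalence class.\\

Our isomorphisms come from classification theory, so they are not canonical. In contrast with \cite{DEGY}, we do not claim that $X$ is the solenoid of $\tilde g$, or that the isomorphism in Theorem \ref{A}(2) respects the circle actions. We do not know whether $L$ can always be taken trivial if higher dimensions are allowed.

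\section{Preliminaries}\label{sec:prelim}

This section fixes notation and records the results that we quote. Traces are nonzero, densely defined and lower semicontinuous. Kasparov products are written as compositions.

\subsection{Classification}
Let $\mathcal C$ be the class of stable, simple, separable, non-elementary $C^*$-algebras that have finite nuclear dimension, satisfy the UCT, contain a nonzero projection, and have a unique trace $\tau$ up to scaling.
\begin{enumerate}
\item[(C1)] For $B\in\mathcal C$, every element of $K_0(B)$ with positive trace is the class of a projection. For $B,B'\in\mathcal C$, every isomorphism $K_*(B)\cong K_*(B')$ that matches the traces up to a positive scalar is induced by an isomorphism $B\cong B'$. This is the classification theorem \cite{GLN,TWW}, applied to unital corners.
\item[(C2)] If $B\in\mathcal C$ has real rank zero and an automorphism scales its trace by a factor other than $1$, then the crossed product is simple and purely infinite \cite{Ror}.
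\item[(C3)] $KK$-equivalent stable Kirchberg algebras are isomorphic \cite{Phi}.
\end{enumerate}

\subsection{Smale spaces}
Unless stated otherwise, $(X,\varphi)$ is an infinite mixing Smale space with entropy $\log\lambda>0$. The bracket $[x,y]$ lies in the local stable set of $x$ and in the local unstable set of $y$. Fix distinct periodic orbits $\mathbf P$ and $\mathbf Q$. Then $S$ is the $C^*$-algebra of stable equivalence on $X^u(\mathbf P)$, and $U$ is that of unstable equivalence on $X^s(\mathbf Q)$. Both act faithfully on $\HH=\ell^2(X^h)$, where $X^h=X^u(\mathbf P)\cap X^s(\mathbf Q)$ is dense in $X$. The automorphism $\alpha$ is implemented by $\delta_x\mapsto\delta_{\varphi(x)}$.
\begin{enumerate}
\item[(S1)] The algebras $S$, $U$ and $S\otimes U$ belong to $\mathcal C$. The algebra $S$ has real rank zero, $\tau\circ\alpha=\lambda\tau$, and $S\rtimes\Z$ is a stable Kirchberg algebra \cite{PS,DS,DGY}.
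\item[(S2)] The zeta function of $\varphi$ is rational, and $\lambda^{-n}\#\Fix(\varphi^n)\to1$ \cite[Chapter 7]{Rue}, \cite{PutH}.
\item[(S3)] For $a\in S$ and $b\in U$, the operator $ab$ is compact and $\|\alpha^n(a)b-b\alpha^n(a)\|\to0$ as $n\to\infty$ \cite[Section 6]{KPW}.
\item[(S4)] For irreducible $X$ one has $K_i(U\rtimes\Z)\cong K^{i+1}(S\rtimes\Z)$ \cite{KPW}.
\end{enumerate}

\subsection{Fell algebras and spans}\label{sub:spans}
A \emph{space} is a second countable space covered by locally compact Hausdorff open sets. It has dimension at most $d$ if these sets have covering dimension at most $d$. Compact spaces need not be Hausdorff.

For a space $M$, choose a surjective local homeomorphism $\psi:Z\to M$ with $Z$ Hausdorff, and put $C^*(M)=C^*(R(\psi))\otimes\K$, where $R(\psi)=Z\times_MZ$. This is a Fell algebra with spectrum $M$, and it does not depend on $\psi$ up to canonical Morita equivalence \cite[Sections 1 and 6]{DEGY}. Its $K$-theory and $K$-homology are denoted by $K^*(M)$ and $K_*(M)$. Since $R(\psi)$ is principal, its traces correspond to locally finite Borel measures on $M$.

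A continuous map $\iota:N\to M$ is \emph{proper} if, for each Hausdorff open set $O\subseteq M$, the set $\iota^{-1}(O)$ is Hausdorff and $\iota^{-1}(O)\to O$ is proper. It suffices to check this on an open cover. The property is preserved by composition and base change.

\begin{definition}
A \emph{span} $c=(N,\iota,f,L)$ from a compact space $M$ to a compact space $M'$ consists of a proper map $\iota:N\to M$, a local homeomorphism $f:N\to M'$, and a Hermitian line bundle $L$ on $N$. The line bundle is trivial if it is not mentioned.
\end{definition}

Here $N$ is compact, so the fibres of $f$ have bounded cardinality. A span defines a correspondence from $C^*(M)$ to $C^*(M')$, by completing the compactly supported sections of $L$ over $Z\times_MN\times_{M'}Z'$ and stabilizing. With $\psi_N:Z\times_MN\to N$, it is the composite of three operations: pullback along the proper map $Z\times_MN\to Z$, tensoring with $L$, and the wrong way map $f_!$ given by the open inclusion $R(\psi_N)\subseteq R(f\psi_N)$. The left action is therefore by compact operators, and we get a class $[c]\in KK(C^*(M),C^*(M'))$.

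Spans are composed by taking fibre products and tensoring the line bundles. Convolution identifies the correspondence of a composite with the tensor product of the correspondences, as in \cite[Section 6]{DEGY} and \cite{AKM}. Disjoint unions give sums, and products give external products.

For a span from $M$ to itself write $c^k=(N_k,\iota_k,f_k,L_k)$, so that
\[
N_k=\{(z_0,\dots,z_{k-1})\in N^k: f(z_i)=\iota(z_{i+1})\}.
\]
We call $z\in N_k$ a \emph{path} of length $k$ from $\iota_k(z)=\iota(z_0)$ to $f_k(z)=f(z_{k-1})$.

The correspondence $E$ in Theorem \ref{A} is that of the span $(\tilde Y,\id,\tilde g,L)$. It is full, because $\tilde g$ is onto. By stability it is isomorphic to $A$ as a right module, so $E\cong{}_\beta A$ for a nondegenerate monomorphism $\beta$ of $A$. We also write $\beta$ for its extension to an automorphism of $B=\varinjlim(A,\beta)$. By \cite[Proposition 5.2]{DEGY},
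\begin{equation}\label{eq:CP}
O_E\cong B\rtimes_\beta\Z .
\end{equation}

\subsection{Presentations of automorphisms}

\begin{definition}
An automorphism $\gamma$ of a graded abelian group $K=K_0\oplus K_1$ is \emph{stationary} if there is a finitely generated graded subgroup $H$ with $\gamma H\subseteq H$ and $\bigcup_n\gamma^{-n}H=K$. It is \emph{Perron}, with value $\lambda>1$, if in addition $\lambda$ is an algebraically simple eigenvalue on $K\otimes\C$, it occurs on $K_0\otimes\C$, and all other eigenvalues have smaller modulus.
\end{definition}

In the stationary case $K$ has finite rank. Its torsion subgroup is finite, because $\gamma$ permutes the torsion subgroup of $H$.

Let $\Sigma=C_0(\R)$. For a prime power $q$, let $T_q$ be a separable nuclear UCT algebra with $K_0=0$ and $K_1=\Z/q$. The \emph{basic objects} are $\C$, $\Sigma$, $T_q$ and $\Sigma T_q$. Their endomorphism rings in $KK$ are $\Z$, $\Z$, $\Z/q$ and $\Z/q$. A \emph{finite object} is a separable nuclear UCT algebra with finitely generated $K$-theory. It is $KK$-equivalent to a finite sum of basic objects.

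Let $\gamma$ be an automorphism of a separable nuclear UCT algebra $B$. A finite object $D$ and a class $a\in KK(D,D)$ \emph{present} $(B,\gamma)$ if some $j\in KK(D,B)$ satisfies $[\gamma]j=ja$ and induces an isomorphism $\varinjlim(K_*(D),a)\cong K_*(B)$.

\begin{lemma}\label{present}
\begin{enumerate}
\item If $\gamma_*$ is stationary, then $(B,\gamma)$ has a presentation with $j_*$ injective.
\item If $(D,a)$ presents $(B,\gamma)$, then $(B,\gamma)$ is $KK^\Z$-equivalent to the cone of the endomorphism $1-ta$ of $C_0(\Z,D)$, where $t$ is translation.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $K=K_*(B)$ and take $D$ with $K_*(D)=H$. Lift the inclusion to $j$ and $\gamma_*|_H$ to $a$. Then $[\gamma]j-ja$ lies in the $\Ext$ term of the UCT sequence. For $m\geq1$ the group $K/mK$ is finite, so some $\gamma_*^{-n}H$ maps onto it, and hence so does $H$. Thus $\Ext(H,H)\to\Ext(H,K)$ is onto, and the error can be absorbed into $a$.

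(2) We use \cite{MN}. There is a natural isomorphism $KK^\Z(C_0(\Z,D),B)\cong KK(D,B)$. We orient $t$ so that it acts on this group as $[\gamma]^{-1}$. Then $j\circ(1-ta)=0$, so $j$ factors through the cone. On $K$-theory, $1-ta$ is injective with cokernel $\varinjlim(K_*(D),a)$. By the UCT, the morphism from the cone to $B$ is invertible in $KK$. As $\Z$ is amenable and torsion-free, it is invertible in $KK^\Z$ \cite[Section 8]{MN}.
\end{proof}

For an endomorphism $a$ of a graded group $K$ of finite rank, put
\[
z(a)=\frac{\det(1-ta\mid K_0\otimes\Q)}{\det(1-ta\mid K_1\otimes\Q)} .
\]
Every $h\in1+t\Z[[t]]$ is uniquely a product $\prod_{n\geq1}(1-t^n)^{o_n(h)}$ with $o_n(h)\in\Z$. We call these integers the \emph{exponents} of $h$.

\section{The $K$-theory of the stable algebra}\label{sec:K}

Our aim here is the following theorem. It contains all the restrictions on $\alpha_*$ that are used later.

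\begin{thm}\label{necessary}
The automorphism $\alpha_*$ of $K_*(S)$ is Perron with value $\lambda$. For all $n\geq1$,
\begin{equation}\label{eq:lef}
\#\Fix(\varphi^n)=\Tr(\alpha_*^n\mid K_0(S)\otimes\Q)-\Tr(\alpha_*^n\mid K_1(S)\otimes\Q).
\end{equation}
In particular, $o_n(z(\alpha_*))$ is the number of orbits of length $n$, and so is nonnegative.
\end{thm}

Let $D$ be a separable $C^*$-algebra. By (S3) and nuclearity there is a $*$-homomorphism
\[
\Phi:S\otimes U\otimes D\to\prod_{n\geq0}(\K(\HH)\otimes D)\Big/\bigoplus_{n\geq0}(\K(\HH)\otimes D),\qquad a\otimes b\otimes d\mapsto(\alpha^n(a)b\otimes d)_n .
\]
It assigns to $\zeta\in K_*(S\otimes U\otimes D)$ a sequence $\langle\zeta\rangle_n\in K_*(D)$, well defined up to finitely many terms. The assignment is natural for $*$-homomorphisms in $D$. By the universal property of $KK$, it is natural for $KK$-classes.

Choose $g_1,\dots,g_m\in X^h$ and continuous functions $\chi_k\geq0$ on $X$, supported within $\epsilon$ of $g_k$, with $\sum_k\chi_k^2=1$. Below, ``near'' and ``local'' refer to distances that tend to zero with $\epsilon$. We take $\epsilon$ so small that all brackets are defined and expansiveness applies. As in \cite{KPW}, define an isometry
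\[
V:\HH\to\C^m\otimes\HH\otimes\HH,\qquad V\delta_x=\sum_k\chi_k(x)\,e_k\otimes\delta_{[g_k,x]}\otimes\delta_{[x,g_k]},
\]
and put $p=VV^*$. If $z$ and $w$ lie in the local stable and the local unstable set of $g_l$ respectively, then
\begin{equation}\label{eq:p}
p_{kl}(\delta_z\otimes\delta_w)=(\chi_k\chi_l)([w,z])\,\delta_{[g_k,z]}\otimes\delta_{[w,g_k]},
\end{equation}
and $p_{kl}$ kills the other basis vectors. So $p_{kl}$ is a continuous function with compact support in a product of two bisections, and $p\in M_m(U\otimes S)$. Let $p'\in M_m(S\otimes U)$ be its flip.

\begin{lemma}\label{duality}
For $\xi\in K_*(S)$ and all large $n$, we have $\langle\xi\times[p]\rangle_n=\alpha_*^n(\xi)$.
\end{lemma}

\begin{proof}
Write $V=\sum_{k,z}e_k\otimes\delta_z\otimes V_{k,z}$. Then $V_{k,z}$ is given by the function $\chi_k$ on the graph of $x\mapsto[x,g_k]$, for $x$ in the local unstable set of $z$. Hence $V_{k,z}\in S$. The finite partial sums of $\sum V_{k,z}^*V_{k,z}$ are continuous functions on $X^u(\mathbf P)$ that increase to $1$. By Dini's theorem they converge strictly. Thus $V$ is an adjointable isometry of Hilbert modules $S\to\C^m\otimes\HH\otimes S$, and $a\mapsto VaV^*$ induces the identity on $K$-theory.

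We claim that
\begin{equation}\label{eq:intertwine}
\|(1\otimes\alpha^n(a)\otimes1)V-V\alpha^n(a)\|\to0\qquad(a\in S).
\end{equation}
We may assume that $a$ has compact support in a basic bisection, the graph of a local homeomorphism $h$. Then $\alpha^n(a)\delta_x=a_n(x)\delta_{h_n(x)}$, where $h_n=\varphi^nh\varphi^{-n}$ and $a_n(x)=a(h\varphi^{-n}x,\varphi^{-n}x)$. For large $n$, the map $h_n$ moves points along local stable sets by a distance that tends uniformly to zero, and it takes local unstable sets to local unstable sets. For $x$ near $g_k$, the points $\varphi^{-n}x$ and $\varphi^{-n}[g_k,x]$ are exponentially close in an unstable set. Hence
\[
a_n([g_k,x])-a_n(x)\to0,\qquad\chi_k(h_n(x))-\chi_k(x)\to0
\]
uniformly. If $n$ is large and one of $a_n(x)$, $a_n([g_k,x])$ is nonzero, then
\[
h_n([g_k,x])=[g_k,h_n(x)],\qquad[h_n(x),g_k]=[x,g_k].
\]
So the $k$-th component of the difference in \eqref{eq:intertwine} sends distinct basis vectors to uniformly small multiples of distinct basis vectors. This proves the claim.

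By \eqref{eq:intertwine}, $\Phi(a\otimes p)$ is represented by $(V\alpha^n(a)V^*)_n$. The lemma follows.
\end{proof}

\begin{lemma}\label{count}
For all large $n$, we have $\langle[p']\rangle_n=\#\Fix(\varphi^n)$.
\end{lemma}

\begin{proof}
Approximate the function in \eqref{eq:p} uniformly by sums of elementary tensors on the same product of bisections. This shows that $\Phi(p')$ is represented by the matrices $F^n$ with
\[
F^n_{kl}\delta_z=(\chi_k\chi_l)([w,z])\,\delta_{\varphi^n[w,g_k]},\qquad w=\varphi^{-n}[g_k,z].
\]
The value is zero unless $z$ and $w$ lie in the local stable and the local unstable set of $g_l$.

For $y\in\Fix(\varphi^n)$ near $g_k$, put $z_k(y)=[g_k,\varphi^n[y,g_k]]\in X^h$. This point lies in the local stable set of $g_k$, its image under $\varphi^{-n}$ lies in the local unstable set of $g_k$, and its orbit stays near that of $y$ between the times $-n$ and $0$. By expansiveness, these properties characterize $z_k(y)$, and $z_k$ is injective. So
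\[
J_n\delta_y=\sum_k\chi_k(y)\,e_k\otimes\delta_{z_k(y)}
\]
defines an isometry on $\ell^2(\Fix(\varphi^n))$.

If $F^n_{kl}\delta_z\neq0$, then $z$ and $\varphi^{-n}z$ are both near $g_l$. The closing lemma gives $y\in\Fix(\varphi^n)$ with $z=z_l(y)$. Now let $z=z_l(y)$ with $y$ near $g_k$ and $g_l$. Then $z$ and $w$ are exponentially close to $[g_l,y]$ and $[y,g_l]$, so $[w,z]$ is exponentially close to $y$. Also $\varphi^n[w,g_k]$ has the properties that characterize $z_k(y)$. Therefore $\|F^n-J_nJ_n^*\|\to0$, and $J_nJ_n^*$ has rank $\#\Fix(\varphi^n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{necessary}]
By the UCT, $S$ is $KK$-equivalent to a commutative algebra, and hence to an inductive limit of finite objects. So $[p]$ comes from $K_0(U\otimes D)$ along some $j\in KK(D,S)$ with $D$ finite. By Lemma \ref{duality} and naturality, each $\xi\in K_*(S)$ satisfies $\alpha_*^n\xi\in j_*K_*(D)$ for large $n$. The subgroup
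\[
H=\{\xi:\alpha_*^n\xi\in j_*K_*(D)\text{ for all }n\geq0\}
\]
shows that $\alpha_*$ is stationary.

Let $(\xi_i)$ be a homogeneous basis of $K_*(S)\otimes\Q$. By the K\"unneth theorem, $[p]=\sum_i\eta_i\times\xi_i$ rationally, with $\eta_i\in K_*(U)\otimes\Q$ of the same degree as $\xi_i$. Then $[p']=\sum_i(-1)^{\deg\xi_i}\xi_i\times\eta_i$, and Lemma \ref{duality} gives
\begin{equation}\label{eq:expand}
\alpha_*^n\xi=\sum_i\langle\xi\times\eta_i\rangle_n\,\xi_i\qquad(n\text{ large}).
\end{equation}
With Lemma \ref{count} this proves \eqref{eq:lef} for large $n$. By (S2), both sides of \eqref{eq:lef} are linear combinations of sequences $\mu^n$ with $\mu\neq0$, for all $n\geq1$. Hence they agree for all $n\geq1$.

If $\zeta\in K_0(S\otimes U)$ has positive trace, then it is the class of a projection by (C1), so $\langle\zeta\rangle_n\geq0$ for large $n$. Applying this to integer combinations of an arbitrary $\zeta$ and $[p']$, and using (S2), we get
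\[
\lambda^{-n}\langle\zeta\rangle_n\to\tau(\zeta)/\tau(p').
\]
The trace on $S\otimes U$ is the product trace. It vanishes on a product of two odd classes, since such a product is an image of the Bott class of the two-torus. By \eqref{eq:expand}, the operators $\lambda^{-n}\alpha_*^n$ on $K_*(S)\otimes\R$ converge to an operator that is zero on $K_1$ and factors through $\tau$ on $K_0$. The limit is nonzero because $\tau\circ\alpha=\lambda\tau$. So it has rank one, and $\alpha_*$ is Perron with value $\lambda$.
\end{proof}

\section{Expansive dynamics from spans}\label{sec:dyn}

We now pass from a span to a local homeomorphism, and give conditions under which the resulting inductive limit belongs to $\mathcal C$.

\subsection{The path space}
Recall from \cite{DEGY} that $\tilde g$ is \emph{forward orbit expansive} if there is a finite open cover with the following property: if $\tilde g^n(y)$ and $\tilde g^n(y')$ lie in a common member for every $n\geq0$, then $y=y'$.

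From now on the compact spaces $M$, $M'$ carry a continuous pseudometric $d$ which, near each point, is a metric inducing the topology. Products carry the maximum pseudometric. A span is \emph{$\kappa$-Lipschitz} if each point of $N$ has a neighbourhood on which
\begin{equation}\label{eq:lip}
d(\iota z,\iota z')\leq\kappa\,d(fz,fz').
\end{equation}
It is \emph{contracting} if this holds for some $\kappa<1$.

Let $c$ be a span from $M$ to itself with $f$ onto. Put
\[
\tilde Y=\varprojlim N_k=\{(z_0,z_1,\dots):f(z_i)=\iota(z_{i+1})\},
\]
and let $\tilde g$ be the shift. Pull $L$ back to $\tilde Y$ along the first coordinate, and put $\iota_\infty(z_0,z_1,\dots)=\iota(z_0)$. Let $A$, $E$, $B$ and $\beta$ be as in Subsection \ref{sub:spans}.

\begin{prop}\label{path}
The space $\tilde Y$ is compact and locally Hausdorff, $\dim\tilde Y\leq\dim M$, and $\tilde g$ is a surjective local homeomorphism. If $C^*(M)$ is a finite object, then $(C^*(M),[c])$ presents $(B,\beta)$. If some power of $c$ is contracting, then $\tilde g$ is forward orbit expansive.
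\end{prop}

\begin{proof}
The maps $N_{k+1}\to N_k$ are base changes of $\iota$. So they are proper, and so are the projections $\pi_k:\tilde Y\to N_k$ and $\iota_\infty$. Over a compact subset of a Hausdorff open set in $M$, the space $\tilde Y$ is an inverse limit of compact metrizable spaces that embed locally in $M$. This proves the assertions about $\tilde Y$.

The map $(\pi_k,\tilde g^k)$ identifies $\tilde Y$ with $N_k\times_M\tilde Y$. Thus $\tilde g^k$ is the base change of $f_k$ along $\iota_\infty$. In particular $\tilde g$ is a surjective local homeomorphism, $[E]\iota_\infty^*=\iota_\infty^*[c]$, and
\[
[E]^k\pi_k^*(\xi)=\iota_\infty^*(f_k)_!(\xi\otimes L_k)\qquad(\xi\in K^*(N_k)).
\]
Since $C^*(\tilde Y)=\varinjlim C^*(N_k)$, this shows that $\iota_\infty^*$ induces a surjection from $\varinjlim(K^*(M),[c])$ onto $K_*(B)$. If $\iota_\infty^*\xi=0$, then $\iota_k^*\xi=0$ for some $k$, and so $[c]^k\xi=0$. Hence the surjection is injective.

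For the last assertion, replace $c$ by a contracting power. This replaces $\tilde g$ by a power, and a cover that works for the power works for $\tilde g$. Cover $N$ by finitely many open sets on which \eqref{eq:lip} holds and $d(f\cdot,f\cdot)$ is a metric. Pull this cover back to $\tilde Y$. Suppose that $z_i$ and $z_i'$ lie in a common member for every $i$. The numbers $d_i=d(fz_i,fz_i')=d(\iota z_{i+1},\iota z_{i+1}')$ are bounded and satisfy $d_i\leq\kappa d_{i+1}$. So they vanish, and $z_i=z_i'$ for all $i$.
\end{proof}

\subsection{Branched complexes and primitive spans}

\begin{definition}
A \emph{branched graph} $M$ is given by finite sets $M^0$ of vertices and $M^1$ of edges, a positive length for each edge $e$, and two nonempty sets $\partial_0e,\partial_1e\subseteq M^0$. Its points are $M^0\sqcup(M^1\times(0,1))$. The edges are open and have their usual topology. A basic neighbourhood of a vertex $v$, called a \emph{star}, is
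\[
\{v\}\cup\bigcup_{e:\,v\in\partial_0e}e\times(0,\epsilon)\cup\bigcup_{e:\,v\in\partial_1e}e\times(1-\epsilon,1),\qquad\epsilon<1/2 .
\]
\end{definition}

So one end of an edge may converge to several vertices. The space $M$ is compact and locally Hausdorff. Identifying the vertices within each $\partial_ie$ gives an ordinary metric graph. We pull back its path metric, truncated at $1$.

A \emph{complex} is a finite disjoint union of branched graphs and of products of two branched graphs. Its \emph{cells} are vertices, open edges and products of these, and its vertices are the cells of dimension zero. A span between complexes is \emph{cellular} if the preimage under $f$ of each cell is a finite disjoint union of \emph{sheets}, each mapped homeomorphically onto the cell by $f$ and into a single cell by $\iota$. Unions, products and composites of cellular spans are cellular. We will use the following observation.
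\begin{enumerate}
\item[($\dagger$)] A compact subset of $N$ that contains a sheet contains a point that $f$ maps to a vertex.
\end{enumerate}
Indeed, lift to the sheet a sequence that tends to a corner of the cell, and take a cluster point.

A cellular span from $M$ to itself is \emph{primitive} if there are an isolated point $*\in M$ and $m\geq1$ such that, for every $k\geq m$, there are paths of length $k$ from $*$ to every point and from every vertex to $*$. Let $\nu_k(x)$ be the number of paths of length $k$ from $*$ to $x$. We call $\limsup_k\nu_k(*)^{1/k}$ the \emph{growth} of the span.

\begin{prop}\label{primitive}
Let $c$ be a primitive span of growth $\rho>1$ that has a contracting power. Then $B\in\mathcal C$, and $\tau\circ\beta=\lambda'\tau$ for some $\lambda'\geq\rho$.
\end{prop}

\begin{proof}
The algebra $A$ is a finite sum of ideals that are Morita equivalent to commutative algebras with finite-dimensional spectrum. So $A$ and $B$ have finite nuclear dimension \cite{WZ} and satisfy the UCT. They are stable. The set $\iota_\infty^{-1}(*)$ is nonempty, clopen and compact Hausdorff. It gives a projection $e\in A$ with rank one there and rank zero elsewhere.

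For simplicity it suffices to show that every nonempty open set $O\subseteq\tilde Y$ satisfies $\tilde g^n(O)=\tilde Y$ for some $n$. After applying a power of $\tilde g$, we may assume that $O\supseteq\iota_\infty^{-1}(O_0)$, where $O_0$ is an open neighbourhood of a point $x=\iota_\infty(y)$. Let $K\subseteq O_0$ be a small compact neighbourhood of $x$ within its cell. The map $\iota_k$ takes the sheet through $\pi_k(y)$ into the cell of $x$, and the diameter of the image tends to zero. So for large $k$ this sheet lies in the compact set $\iota_k^{-1}(K)$. By ($\dagger$) there is a path of length $k$ from $O_0$ to a vertex. It continues in $2m$ steps to any point of $M$. Hence $\tilde g^{k+2m}(O)=\tilde Y$.

The corner $eBe$ is an inductive limit of unital subhomogeneous algebras, so $B$ has a trace. To prove uniqueness we first compare the numbers $\nu_k$. The paths of length $k$ from $*$ to $x$ lie in distinct sheets over the cell of $x$, and these sheets lie in the compact Hausdorff space $\iota_k^{-1}(*)$. Lift to all of them one sequence that tends to a corner. Along a subsequence, the lifts converge to points over vertices. The limits are distinct because $f_k$ is locally injective. Therefore
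\[
\nu_k(x)\leq\sum_{v\text{ a vertex}}\nu_k(v)\leq\nu_{k+m}(*).
\]
If $C$ bounds the fibres of $f$, it follows that for $k\geq m$,
\begin{equation}\label{eq:doeblin}
\nu_{k+m}(x)\leq C^{2m}\max\nu_{k-m}\leq C^{2m}\nu_k(*).
\end{equation}

Let $\tau$ be a trace with $\tau(e)=1$. Its restriction to the $k$-th copy of $A$ is a finite measure $\tilde\mu_k$ on $\tilde Y$, and $\tilde\mu_k$ is the pullback of $\tilde\mu_{k+1}$ along $\tilde g$. Let $\mu_k$ be its image on $M$. The image of $\tilde\mu_k$ on $N_n$ is the pullback of $\mu_{k+n}$ along $f_n$. So the $\mu_k$ with $k\geq m$ determine $\tau$, and each $\nu_k\mu_k$ is a probability measure. Moreover, $\nu_k\mu_k$ is the image of $\nu_{k+m}\mu_{k+m}$ under the Markov kernel
\[
x\mapsto\nu_{k+m}(x)^{-1}\sum_{f_m(z)=x}\nu_k(\iota_mz)\,\delta_{\iota_mz}.
\]
By \eqref{eq:doeblin}, this kernel always gives $*$ mass at least $C^{-2m}$. It therefore contracts total variation distance by the factor $1-C^{-2m}$. Iterating, we see that two normalized traces give the same measures $\nu_k\mu_k$. Since $\nu_k>0$ for $k\geq m$, the trace is unique.

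It follows that $\tau\circ\beta=\lambda'\tau$ for some $\lambda'>0$, and that $\mu_k=(\lambda')^{-k}\mu_0$. Then $1\geq\nu_k(*)\mu_k(*)=\nu_k(*)(\lambda')^{-k}$, so $\lambda'\geq\rho>1$. In particular $B$ is not elementary.
\end{proof}

\section{Realizing $KK$-classes by spans}\label{sec:flex}

This section provides the spans from which the models will be assembled.

\subsection{Chain maps}
Let $M$ be a branched graph. We identify a set of vertices with its sum, and form the chain complex $C_1(M)=\Z M^1\to C_0(M)=\Z M^0$ with $\partial e=\partial_1e-\partial_0e$. The open edges define an extension
\[
0\to I\xrightarrow{\ i\ }C^*(M)\xrightarrow{\ \varrho\ }\C^{M^0}\otimes\K\to0,
\]
where $I$ is $KK$-equivalent to a sum of copies of $\Sigma$ indexed by $M^1$. The boundary map is the transpose $\partial^T$. So $K^0(M)=\ker\partial^T$ and $K^1(M)=\operatorname{coker}\partial^T$, and $C^*(M)$ is a sum of objects $\C$, $\Sigma$ and $T_q$.

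A class $\phi\in KK(C^*(M),C^*(M'))$ is \emph{compatible} with a chain map $(\phi_0,\phi_1):C_*(M')\to C_*(M)$ if $\phi\,i=i'\phi_1^T$ and $\varrho'\phi=\phi_0^T\varrho$.

\begin{lemma}\label{chain}
Every class is compatible with some chain map. Two classes compatible with the same chain map are equal.
\end{lemma}

\begin{proof}
Since $i'$ is onto on $K_1$, the class $\phi\,i$ factors through $i'$. Completing to a morphism of exact triangles gives the chain map.

Suppose that $\phi\,i=0$ and $\varrho'\phi=0$. The first equation shows that $\phi$ is zero on $K_1$, so it vanishes on the summands $\Sigma$. The second shows that $\phi$ factors through $I'$. It then vanishes on the other summands, because $KK(\C,\Sigma)=KK(T_q,\Sigma)=0$.
\end{proof}

Write a $1$-chain $b$ as a sum of terms $\pm e$ without cancellation. Let $\operatorname{in}(b)$ be the sum of $\partial_0e$ over the terms $+e$ and of $\partial_1e$ over the terms $-e$. Put $\operatorname{out}(b)=\operatorname{in}(-b)$. A chain map is \emph{positive} if $\phi_0(v')\geq0$ for all vertices $v'$ and $\phi_0(\partial_0e')\geq\operatorname{in}(\phi_1e')$ for all edges $e'$.

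\begin{lemma}\label{positive}
A positive chain map is compatible with the class of a cellular span from $M$ to $M'$. The span is $\kappa$-Lipschitz if, for each $e'$, every edge that occurs in $\phi_1(e')$ is at most $\kappa$ times as long as $e'$.
\end{lemma}

\begin{proof}
We build $N$ as a branched graph. Over a vertex $v'$, place one vertex for each term $v$ of $\phi_0(v')$, and let $\iota$ map it to $v$. For an edge $e'$, the chain map equation gives
\begin{equation}\label{eq:rem}
\phi_0(\partial_0e')-\operatorname{in}(\phi_1e')=\phi_0(\partial_1e')-\operatorname{out}(\phi_1e')\geq0 .
\end{equation}
Over $e'$, place one edge for each term $\pm e$ of $\phi_1(e')$, and let $\iota$ map it affinely onto $e$ with the indicated orientation. Also place one edge for each term $v$ of \eqref{eq:rem}, on which $\iota$ has the constant value $v$.

By \eqref{eq:rem}, the vertices over $\partial_0e'$ can be partitioned among the initial ends of these edges as follows. The end of a nonconstant edge is mapped by $\iota$ bijectively onto the corresponding end of $e$. The end of a constant edge is a single vertex with the right value. Do the same over $\partial_1e'$.

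Each vertex of $N$ now has exactly one leg over each leg at its image in $M'$. So $f$ is a local homeomorphism, and $\iota$ is continuous. The preimage under $\iota$ of an open edge is a finite union of copies of that edge. The preimage of a star at $v$ is an ordinary finite graph, collapsed to $v$, with finitely many half-open legs attached, each mapped homeomorphically onto a leg of the star. Hence $\iota$ is proper. The correspondence induces $\phi_1^T$ on the ideals and $\phi_0^T$ on the quotients. The Lipschitz bound can be checked on each leg.
\end{proof}

\subsection{Flexibility}
A branched graph is \emph{balanced} if it comes with a function $n:M^0\to\Z_{>0}$ whose linear extension satisfies $n(\partial_0e)=n(\partial_1e)$ for all $e$. By Lemma \ref{positive}, the function $n$ defines a span $\bx_M$ from a point to $M$, with $f$ onto. The sum of the vertices defines a span $\by_M$ from $M$ to a point. For a complex built from balanced graphs, define $\bx_M$ and $\by_M$ by taking products and unions. The composite $\bu=\bx_{M'}\by_M$ is a $0$-Lipschitz cellular span from $M$ to $M'$. We use the same symbols for the $KK$-classes.

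A complex is \emph{admissible} if it is built from balanced graphs, and in each product $M_1\times M_2$ the group $K^1(M_1)$ is finite and $K^1(M_2)$ is free.

\begin{prop}\label{flexible}
Let $M$ and $M'$ be admissible, let $\phi\in KK(C^*(M),C^*(M'))$, and let $\kappa>0$. For large $R$, both $R\bu+\phi$ and $R\bu-\phi$ are classes of $\kappa$-Lipschitz cellular spans. If $M$ and $M'$ are branched graphs, then the line bundles can be taken trivial.
\end{prop}

\begin{proof}
Call a class between complexes built from balanced graphs \emph{flexible} if the conclusion holds for every $\kappa$.

First let $M$ and $M'$ be graphs. Subdivide $M$ until each edge is at most $\kappa$ times as long as every edge of $M'$. Each new vertex is homologous to a sum of old ones. So, for some $C$, the chain $C\sum_{v\in M^0}v$ is homologous to a chain $b$ that has a positive coefficient at every vertex of the subdivision. The chain map that sends $v'$ to $n(v')b$ and edges to zero is compatible with $C\bu$. Adding a large multiple of it to any chain map gives a positive one. By Lemmas \ref{chain} and \ref{positive}, $\phi$ is flexible.

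The flexible classes form groups. They are closed under composition, because
\[
(R\bu'+\phi')(R\bu+\phi)+(R\bu'-\phi')R\bu+R\bu'(R\bu-\phi)=3R^2\bu'\bu+\phi'\phi
\]
and $\bu'\bu$ is a positive multiple of the relevant class $\bu$. The same identity shows that they are closed under external products. The Bott class $b$ from a point to $S^1\times S^1$ is flexible, since $\bu\pm b$ is given by a line bundle of degree $\pm1$ on $N=S^1\times S^1$.

Now decompose $C^*(M)$ and $C^*(M')$ into basic objects, using tensor products of decompositions on the products. By admissibility, a product contributes only $\C\otimes\C$, $\C\otimes\Sigma$, $T_q\otimes\C$ and $T_q\otimes\Sigma$. Regard $\C$, $\Sigma$ and $T_q$ as retracts of algebras of graphs, and $\Sigma T_q$ as a retract of the algebra of a graph times a circle. The inclusions and projections of the summands are then external products of classes between graphs. So it suffices to treat morphisms between basic objects.

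Those among $\C$, $\Sigma$ and the $T_q$ are classes between graphs. Those among $\Sigma$ and the $\Sigma T_q$ are their suspensions. The UCT describes the remaining ones:
\begin{itemize}
\item every morphism $\Sigma T_q\to\C$ is zero;
\item a morphism $\C\to\Sigma T_q$ is the Bott class followed by the suspension of a morphism $\Sigma\to T_q$;
\item a morphism $T_{q'}\to\Sigma T_q$ factors through $\C$;
\item a morphism $\Sigma T_q\to T_{q'}$ factors through $\Sigma$.
\end{itemize}
All of these are therefore flexible.
\end{proof}

We fix a word norm $|\cdot|$ on each of the finitely generated groups $KK(D,D')$, with the usual one on $KK(\C,\C)=\Z$. Applying Proposition \ref{flexible} to the generators gives a constant $C$, depending on $M$ and $M'$, such that for every $\phi$,
\begin{equation}\label{eq:cost}
\phi+C|\phi|\bu\quad\text{is the class of a contracting cellular span.}
\end{equation}

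\subsection{Spans with almost trivial zeta function}
Fix $0<r<1$. For a Laurent series $a=\sum a_nt^n$, put $\|a\|=\sum|a_n|r^n$. The next lemma is where non-Hausdorff spaces are used. It allows us to change the action on $K$-theory while hardly changing the zeta function.

\begin{lemma}\label{gadget}
Let $\delta>0$ and let $q$ be a prime power. There are admissible complexes $M$ with contracting cellular spans $\theta$ from $M$ to $M$ of each of the following types:
\begin{enumerate}
\item[(a)] $M$ is a graph, $K^1(M)=\Z$, and $\theta$ acts on this group by a prescribed sign;
\item[(b)] $M$ is a graph, $K^1(M)=\Z/q$, and $\theta$ acts on this group as the identity;
\item[(c)] the torsion summands of $C^*(M)$ are one copy of $\Sigma T_q$ and some copies of $T_q$, and $\theta$ acts as the identity on the torsion subgroup of $K^0(M)$.
\end{enumerate}
In each case, all eigenvalues of $\theta$ on $K^*(M)\otimes\C$ have modulus less than $1/r$, and $\|z([\theta])-1\|<\delta$.
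\end{lemma}

\begin{proof}
Let $d(s)=\sum_{j=0}^{m-1}d_js^j$ with $d_j=\pm1$, and let $\ell>m$. Take vertices $v_i^{\pm1}$ and edges $e_i$ for $i\in\Z/\ell$, with
\[
\partial_1e_i=\sum_jv_{i+j}^{d_j},\qquad\partial_0e_i=\sum_jv_{i+j}^{-d_j}.
\]
This graph is balanced with $n=1$. Give $e_i$ the length $2^{-i/\ell}$ for $0\leq i<\ell$. Subdivide $e_0$ at its midpoint $v_*$. Define a chain map from the graph to its subdivision by $v_i^{\pm1}\mapsto v_{i+1}^{\pm1}$ and $e_i\mapsto e_{i+1}$ for $i\neq\ell-1$, and by
\[
v_{\ell-1}^{\pm1}\mapsto v_0^{\pm1}+v_*,\qquad e_{\ell-1}\mapsto\text{the sum of the two halves of }e_0 .
\]
It is positive. Lemma \ref{positive} gives a $2^{-1/\ell}$-Lipschitz span $\theta$.

To compute its action, replace $v_*$ by the homologous chain $\partial_0e_0$. The edges and the differences $v_i^{+1}-v_i^{-1}$ span an invariant subcomplex, which is a direct summand in each degree. This subcomplex is multiplication by $d(s)$ on $\Z[s]/(s^\ell-1)$, with the chain map acting as $s$. Hence
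\[
K^1(M)\cong\Z[s]/(s^\ell-1,d(s)),\qquad\text{with $\theta$ acting as $s$.}
\]
The quotient complex is free on vertices $v_i$. On it, $v_i\mapsto v_{i+1}$ for $i<\ell-1$, and $v_{\ell-1}\mapsto v_0+\sum_{j<m}v_j$. The subcomplex contributes trivially to $z([\theta])$, so
\[
z([\theta])=1-t^\ell-\sum_{j<m}t^{\ell-j}.
\]
As $\ell\to\infty$ this tends to $1$ locally uniformly in the unit disc. The eigenvalues are roots of unity or reciprocals of zeros of this polynomial. So for large $\ell$ they have modulus less than $r^{-1/2}$.

For (a), take $d=1-s$, or take $d=1+s$ with $\ell$ even. For (b), take $d=1+s+\dots+s^{q-1}$ with $\ell$ prime to $q$. For (c), take the product of a span of type (b) and one of type (a) with sign $+1$, and use the K\"unneth theorem. Eigenvalues multiply under products. So do the Lefschetz numbers $\Lambda_n$, defined by $-tz'/z=\sum\Lambda_nt^n$. For each factor, $\sum|\Lambda_n|r^{n/2}\to0$ as $\ell\to\infty$. Hence $z\to1$ in norm for the product as well.
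\end{proof}

\section{Matrices over power series}\label{sec:series}

In this section we solve the realization problem with power series in place of polynomials.

\subsection{Diagonalization}
Let $\W_r$ be the ring of integer Laurent series that have finite principal part and radius of convergence greater than $r$. A power series in $\W_r$ with constant term $1$ is a unit exactly when it has no zero in $|t|\leq r$. For such a unit $h$, M\"obius inversion gives $|o_n(h)|\leq\sum_{k\leq n}|(\log h)_k|$. Therefore
\begin{equation}\label{eq:exponents}
\sum_n|o_n(h)|r^n\leq\|\log h\|/(1-r),
\end{equation}
and the tails $\prod_{n>N}(1-t^n)^{o_n(h)}$ tend to $1$ in norm.

A \emph{matrix} on a finite object $D$ is an element of $KK(D,D)\otimes\W_r$. We view it as a Laurent series and give it the norm $\sum|a_n|r^n$. Multiplication is continuous. A matrix is \emph{elementary} if it has the form $\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$ for some decomposition of $D$ as a direct sum in $KK$.

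We write $G\approx G'$ if, after adding identity blocks and identifying the objects by a $KK$-equivalence, $G'$ is obtained from $G$ by multiplying on both sides by elementary matrices. If all matrices involved are Laurent polynomials, we say that $G$ and $G'$ are \emph{polynomially equivalent}. For invertible $d$, the Schur complement and Whitehead's lemma give
\[
\begin{pmatrix}a&b\\c&d\end{pmatrix}\approx(a-bd^{-1}c)\oplus d,\qquad a\oplus d\approx ad,
\]
the latter when $a$ and $d$ act on the same object.

\begin{lemma}\label{PID}
Let $R=\Z[t,t^{-1}]$. Let $\mathcal S$ be the set of integer polynomials with constant term $1$ and no zero in $|t|\leq r$. Then $R_{\mathcal S}\subseteq\W_r$ is a principal ideal domain, and $SK_1(R_{\mathcal S})=0$.
\end{lemma}

\begin{proof}
A maximal ideal $\mathfrak m$ of $R$ is determined by a prime $p$ and an irreducible $\pi\in\mathbb F_p[t]$ with $\pi(0)=1$. Choose $0\leq a_n<p$ inductively so that $\prod(1-t^n)^{a_n}\equiv\pi$ modulo $p$. This product is holomorphic and has no zero in the unit disc. So a Taylor polynomial $s$ of high degree lies in $\mathcal S$, and $\mathfrak m=(p,s)$. Thus every maximal ideal meets $\mathcal S$. It follows that $R_{\mathcal S}$ is a unique factorization domain of dimension at most one, and so a principal ideal domain.

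Since $R$ is regular, there is a localization sequence \cite[Chapter V]{Wei}
\[
K_1(R)\to K_1(R_{\mathcal S})\xrightarrow{\ \partial\ }K_0(\mathcal T),
\]
where $\mathcal T$ is the category of finitely generated $\mathcal S$-torsion modules. Its $K_0$ is generated by the classes $[R/\mathfrak p]$ for primes $\mathfrak p$ that meet $\mathcal S$. A prime of height one of this kind is generated by some $s\in\mathcal S$, and $[R/s]=\partial[s]$. For $\mathfrak m=(p,s)$ as above, the exact sequence $0\to R/s\xrightarrow{p}R/s\to R/\mathfrak m\to0$ gives $[R/\mathfrak m]=0$. Finally, $K_1(R)=\{\pm t^n\}$ by the Bass--Heller--Swan theorem. So $K_1(R_{\mathcal S})$ is generated by units.
\end{proof}

We say that $G$ \emph{has diagonal} $(\Delta_P)$ if $G\approx\bigoplus_P\Delta_P\cdot1_P$. Here $P$ runs over the basic objects, each $\Delta_P$ is a power series with constant term $1$, and almost all $\Delta_P$ equal $1$. For $P=T_q$ and $P=\Sigma T_q$ the coefficients lie in $\Z/q$. Every such series over $\Z/q$ converges and is invertible. We do not need a diagonal to be unique.

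\begin{lemma}\label{diagonal}
Let $a\in KK(D,D)$. Suppose that $a$ has at most one eigenvalue of modulus at least $1/r$ on $K_*(D)\otimes\C$, counted with multiplicity. Then $1-ta$ has a diagonal with
\[
\Delta_\C=\det(1-ta\mid K_0(D)\otimes\Q),\qquad\Delta_\Sigma=\det(1-ta\mid K_1(D)\otimes\Q),
\]
and with $\Delta_P=1$ whenever $P$ does not occur in $D$. If a given torsion object $P$ occurs once and the corresponding diagonal entry of $a$ is $1$, then we can take $\Delta_P=1-t$.
\end{lemma}

\begin{proof}
Eliminate the torsion summands one at a time by Schur complements, starting with the given one. The pivots are invertible because they have constant term $1$. The entries among the summands $\C$ and $\Sigma$ do not change, since the corrections have torsion coefficients. We are left with one integer polynomial matrix on the copies of $\C$ and one on the copies of $\Sigma$.

The determinant $\Delta$ of each is a unit or a prime in $R_{\mathcal S}$. By the Smith normal form, the matrix is $G_1\operatorname{diag}(\Delta,1,\dots,1)G_2$ with $G_1,G_2\in SL(R_{\mathcal S})$. By Lemma \ref{PID}, $G_1$ and $G_2$ are stably products of elementary matrices.
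\end{proof}

\subsection{A factorization}
Call an integer power series \emph{nonnegative} if it has nonnegative coefficients and no constant term. Inequalities between series are coefficientwise, and $|a|$ denotes the series $\sum|a_n|t^n$.

\begin{lemma}\label{factor}
Let $1/\lambda<r<1$. Let $h\in\W_r$ be a power series with constant term $1$ and nonnegative exponents. Suppose that its only zero in $|t|\leq r$ is a simple zero at $1/\lambda$. After decreasing $r$ within $(1/\lambda,1)$, we can write
\[
h=(1-w)\prod_{i=1}^k(1-u_i),
\]
where $w,u_i\in\W_r$ are nonnegative, each $1-u_i$ is a unit, $w(r)>1$, and $w_n>0$ for all large $n$.
\end{lemma}

\begin{proof}
Choose $n_0$ with $\sum_{n\geq n_0}\lambda^{-n}<1$, and expand the difference greedily in base $\lambda$. This gives a nonnegative series $a$ with bounded, eventually positive coefficients and $a(1/\lambda)=1$. The only zero of $1-a$ in $|t|\leq1/\lambda$ is a simple zero at $1/\lambda$. After decreasing $r$, we may assume that $e=h/(1-a)$ is a unit of $\W_r$.

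Let $b$ be a truncation of $a$ that has two consecutive positive coefficients and satisfies $b(r)>1$. Then $b(\rho)=1$ for some $\rho\in(1/\lambda,r)$. We have
\[
1-a=(1-b)(1-c),\qquad c=(a-b)/(1-b).
\]
The coefficients of $1/(1-b)$ are asymptotic to a positive multiple of $\rho^{-n}$. So $c_n\geq r^{-n}$ for large $n$.

If $g$ is nonnegative and $g_n>0$, then
\[
1-g=(1-t^n)\Bigl(1-\frac{g-t^n}{1-t^n}\Bigr).
\]
The new series is nonnegative. Its $n$-th coefficient is $g_n-1$, the lower ones are unchanged, and the higher ones have not decreased. Applying this repeatedly to the lowest term gives
\[
1-g=(1-g^{(N)})\prod_{n\leq N}(1-t^n)^{o_n(1-g)},
\]
where $g^{(N)}$ is nonnegative, vanishes in degrees at most $N$, and dominates $g$ in higher degrees. Therefore
\[
h=(1-b^{(N)})(1-c^{(N)})(1-\eta)\prod_{n\leq N}(1-t^n)^{o_n(h)},\qquad1-\eta=\prod_{n>N}(1-t^n)^{o_n(e)}.
\]
Take $N$ so large that $\|\eta\|<1/3$ and $c_n\geq r^{-n}$ for $n>N$. Put $v=|\eta|/(1-|\eta|)$. Then $\|v\|<1/2$ and $v$ vanishes in degrees at most $N$. So
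\[
w=(c^{(N)}-v)/(1-v)
\]
is nonnegative, with $w_n>0$ for $n>N$. Since $v=|\eta|+|\eta|v$, the series $u=\eta+v-\eta v$ is also nonnegative. Now $1-w=(1-c^{(N)})/(1-v)$ and $1-u=(1-\eta)(1-v)$. Hence
\[
h=(1-w)(1-u)(1-b^{(N)})\prod_{n\leq N}(1-t^n)^{o_n(h)} .
\]
Replace $r$ by a number in $(1/\lambda,\rho)$. Then all factors lie in $\W_r$, and all but the first are units. So $w(1/\lambda)=1$, and $w(r)>1$.
\end{proof}

\subsection{Realization by power series}
Call a pair $(D,a)$, with $D$ finite and $a\in KK(D,D)$, \emph{dynamical} if the induced automorphism of $\varinjlim(K_*(D),a)$ is Perron and $z(a)$ has nonnegative exponents. We write $\lambda$ for the Perron value. We always take $r\in(1/\lambda,1)$ so that the other eigenvalues have modulus less than $1/r$.

A \emph{block} is an invertible matrix $1-\theta$, where $\theta=\sum_{n\geq1}[\theta_n]t^n$ and the $\theta_n$ are contracting cellular spans, possibly empty, from one admissible complex to itself. A direct sum of blocks is a block.

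\begin{prop}\label{series}
Let $(D,a)$ be dynamical. For some $r$, there are a block $1-\theta$ on a complex $M$ and a series $w$ as in Lemma \ref{factor} such that
\[
1-ta\approx(1-w)\oplus(1-\theta).
\]
If $K_0(D)$ is torsion-free, then $M$ is a graph and the line bundles are trivial. If also $K_1(D)=0$, then $M$ is a finite set.
\end{prop}

\begin{proof}
Call $\Delta_\C/\Delta_\Sigma$ the \emph{defect} of a diagonal. Let $P\neq\C$ be a basic object, and let $e$ be an invertible scalar power series on $P$ with constant term $1$. We first construct a block that has a diagonal with $\Delta_P=e$ and with defect arbitrarily close to $1$.

Suppose that $e=1-\epsilon$ with $\|\epsilon\|$ small. For torsion $P$, represent the coefficients of $\epsilon$ by integers in $[0,q)$. Fix a complex from Lemma \ref{gadget} with a summand $P$, a graph unless $P=\Sigma T_q$, and let $\pi$ be the idempotent onto that summand. By Proposition \ref{flexible} there is a constant $C$ such that every coefficient of $\theta=\epsilon\pi+C|\epsilon|\bu$ is the class of a contracting cellular span. We have $\by\pi\bx=0$, because $K_0(P)$ is finite. The two Schur complements of
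\[
\begin{pmatrix}1&C|\epsilon|\by\\ \bx&1-\epsilon\pi\end{pmatrix}
\]
show that $1-\theta\approx(1-C|\epsilon|\,\by\bx)\oplus(1-\epsilon\pi)$. So $1-\theta$ is a block with $\Delta_P=e$. The only other nontrivial entry is $\Delta_\C$, and it tends to $1$ as $\|\epsilon\|\to0$.

A general $e$ is the product of such a series $1-\epsilon$, with $\|\epsilon\|$ as small as we like, and finitely many further factors. For torsion $P$ these can be taken of the form $1-t^n$, by matching the coefficients up to a high degree. For $P=\Sigma$ they can be taken of the form $1\pm t^n$, by \eqref{eq:exponents} and the identity $(1-t^n)^{-1}=\prod_{j\geq0}(1+t^{2^jn})$. By Lemmas \ref{gadget} and \ref{diagonal}, each such factor is the entry $\Delta_P$ of a block $1-t^n[\theta]$ with defect arbitrarily close to $1$. The direct sum of all these blocks is the required one.

Take a diagonal of $1-ta$ from Lemma \ref{diagonal}. Use the construction to correct first the entries at the objects $\Sigma T_q$, then those at the $T_q$, and then the one at $\Sigma$. An entry that is already correct needs no block. Only finitely many $q$ occur, and no step changes an entry treated earlier. We obtain a block $1-\theta'$ whose diagonal agrees with that of $1-ta$ except at $\C$, and whose defect $z'$ is as close to $1$ as we like. Hence
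\[
1-ta\approx h\oplus(1-\theta'),\qquad h=z(a)/z' .
\]

The Perron property gives $o_n(z(a))\sim\lambda^n/n$. So $o_n(z(a))\geq r^{-n}$ for all $n$ beyond some $N$, which does not depend on $\theta'$. By \eqref{eq:exponents} we can arrange that $\sum|o_n(z')|r^n<r^N$. Then $o_n(z')=0$ for $n\leq N$, and $|o_n(z')|\leq r^{-n}$ for all $n$. Thus $h$ has nonnegative exponents, and Lemma \ref{factor} applies. Each $1-u_i$ is a block on a one-point complex, and we add these blocks to $1-\theta'$.

If $K_0(D)$ is torsion-free, then no object $\Sigma T_q$ occurs, so only graphs are used. If also $K_1(D)=0$, then only the blocks $1-u_i$ are used.
\end{proof}

\section{Cuntz--Pimsner models}\label{sec:real}

We now replace the series of Proposition \ref{series} by a single span, and prove Theorem \ref{A}.

\subsection{The realization theorem}

\begin{thm}\label{realize}
Let $(D,a)$ be dynamical. There is a primitive span $c$ on an admissible complex such that
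\begin{enumerate}
\item $1-t[c]$ is polynomially equivalent to $1-ta$;
\item some power of $c$ is contracting;
\item the growth of $c$ exceeds $1$ and the modulus of every eigenvalue of $a$ other than $\lambda$.
\end{enumerate}
If $K_0(D)$ is torsion-free, then the complex is a graph and the line bundle is trivial. If also $K_1(D)=0$, then the complex is a finite set.
\end{thm}

\begin{proof}
Take $r$, $w$, $\theta$ and $M$ from Proposition \ref{series}. Enlarge $M$ by components on which all $\theta_n$ are empty, so that the equivalence there needs identity blocks only on the side of $1-ta$. In the two special cases these components can be graphs and points, respectively.

\emph{Step 1: coupling.} Regard $w$ as a set of loops at a new point $*$, with $w_n$ loops of length $n$. Choose a finite set of these loops whose lengths have greatest common divisor $1$ and whose generating polynomial exceeds $1$ at $r$. Call them \emph{middle letters}. The number of words of total length $n$ in the middle letters is asymptotic to a positive multiple of $\rho^n$ for some $\rho>1/r$. So it is at least $r^{-n}$ for all $n\geq n_1$, for some $n_1$.

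Choose two further loops $\sigma$ and $\omega$, of total length $l$. Choose $k\geq1$ with $\|t^{2k}\by(1-\theta)^{-1}\bx\|<r^{n_1+l}$. By a Schur complement,
\[
G=\begin{pmatrix}1-w+t^{2k}\by(1-\theta)^{-1}\bx&-t^k\by\\-t^k\bx&1-\theta\end{pmatrix}
\]
differs from $(1-w)\oplus(1-\theta)$ by elementary matrices on $C^*(\{*\}\sqcup M)$.

\emph{Step 2: truncation.} Truncate the finitely many elementary matrices that relate $(1-ta)\oplus1$ to $G$. This gives Laurent polynomial matrices $G'$ that are polynomially equivalent to $1-ta$ and arbitrarily close to $G$. A nonzero term of degree $n$ has norm at least $r^n$. So $G'$ agrees with $G$ up to any prescribed degree once it is close enough.

In the three entries that involve $M$, the matrix $1-G'$ differs by a polynomial of small norm from $t^k\by$, from $t^k\bx$, and from a truncation of $\theta$. Apply \eqref{eq:cost} to the coefficients of these differences. In the scalar entry, set aside $\sigma$, $\omega$ and the middle letters, and split the rest into its positive and negative parts. We obtain
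\begin{equation}\label{eq:split}
G'=1-F+\begin{pmatrix}\eta_{11}&\eta_{12}\by\\ \eta_{21}\bx&\eta_{22}\bx\by\end{pmatrix}.
\end{equation}
Here $F$ is a finite sum of terms $t^n[c_e]$, with $n\geq1$ and $c_e$ a nonempty contracting cellular span from $\{*\}$ or $M$ to $\{*\}$ or $M$. The terms include $\sigma$, $\omega$, the middle letters, $t^k\by$ and $t^k\bx$. The $\eta_{ij}$ are nonnegative polynomials. We have $\|\eta_{11}\|<r^{n_1+l}$, and the other three are as small as we like.

Regard $F$ as a directed graph $\Gamma$ with the two nodes $*$ and $M$, and one arrow of length $n$ for each term $t^n[c_e]$. By adding $t^N\by$ to $F$ and $t^N$ to $\eta_{12}$ for a large $N$, we may assume that the longest arrow leaving $M$ is a copy of $\by$.

\emph{Step 3: forbidding words.} Call the arrows $\sigma$ and $t^k\by$ \emph{initial letters}, and call $\omega$ and $t^k\bx$ \emph{final letters}. Consider the words that consist of an initial letter, some middle letters and a final letter. The weight of such a word, meaning the composite of its terms, is a power of $t$ times $1$, $\by$, $\bx$ or $\bx\by$. The four choices of outer letters correspond to the four entries in \eqref{eq:split}.

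Let $l_{ij}$ be the total length of the two outer letters, so that $l_{11}=l$. By Step 2 we may assume that $\|\eta_{ij}\|<r^{n_1+l_{ij}}$. Then the $n$-th coefficient of $\eta_{ij}$ is zero for $n\leq n_1+l_{ij}$, and it is always at most $r^{-(n-l_{ij})}$. So there is a finite set $\mathcal F$ of such words whose weights add up to the last matrix in \eqref{eq:split}.

Form a graph $\Gamma'$ by adding one node for each nonempty proper prefix $s$ of a word in $\mathcal F$. Each new node stands for a one-point space. Keep the arrows of $\Gamma$, except that an initial letter which is such a prefix now ends at its own node. For each new node $s$ and each arrow $e$ leaving $*$, do the following:
\begin{itemize}
\item if $se$ is a new node, add a copy of $e$ from $s$ to $se$;
\item if $se\in\mathcal F$, add nothing;
\item otherwise, add a copy of $e$ from $s$ to the end of $e$ in $\Gamma'$.
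\end{itemize}
In the matrix of $\Gamma'$, with columns indexed by sources, replace each basis element $s$ by $s-*$. This is conjugation by an elementary matrix. The arrows of the third kind cancel, and the matrix becomes
\[
\begin{pmatrix}F&-\Omega\\ I&J\end{pmatrix}.
\]
Here $I$ records the initial letters that are prefixes, $J$ the middle letters that extend a prefix, and $\Omega$ the final letters that complete a word of $\mathcal F$. The matrix $J$ is strictly triangular, and $\Omega(1-J)^{-1}I$ is the total weight of $\mathcal F$. So one minus the matrix of $\Gamma'$ is polynomially equivalent to $1-F+\Omega(1-J)^{-1}I=G'$.

\emph{Step 4: linearization.} If the longest arrow leaving a node $Z$ has length $n$, take copies $Z_0,\dots,Z_{n-1}$ of its space. Join $Z_i$ to $Z_{i+1}$ by the identity span. Let an arrow of length $j$ from $Z$ to $Z'$ give a span from $Z_{j-1}$ to $Z'_0$. Let $c$ be the union of all these spans. Eliminating the copies $Z_i$ with $i>0$ by Schur complements proves (1). Every sufficiently long path uses one of the finitely many contracting spans, and the identity spans are $1$-Lipschitz. This proves (2). The middle letters are still loops at $*$, so the growth is at least $\rho>1/r$. This proves (3).

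It remains to check primitivity. There are loops at $*$ of all large lengths, so it suffices to find paths of bounded length. From $*$ we reach every point of $M$ by $\bx$. We then reach every new node by reading its prefix, and hence every point of every copy.

From a new node we return to $*$ by repeating a middle letter. From a vertex of any copy of $M$ we reach $*$ by the longest arrow, which is a copy of $\by$. From a copy of a one-point node, the longest arrow leads to a one-point node or, by ($\dagger$), to a vertex of $M$. So every vertex has a path to $*$.
\end{proof}

\begin{corollary}\label{GSC}
Let $a$ be a square integer matrix with an algebraically simple eigenvalue $\lambda>1$ that exceeds the modulus of every other eigenvalue. Suppose that $\sum_{d\mid n}\mu(n/d)\Tr(a^d)\geq0$ for all $n\geq1$, where $\mu$ is the M\"obius function. Then $a$ is shift equivalent over $\Z$ to a primitive matrix.
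\end{corollary}

\begin{proof}
The sum equals $n\,o_n(\det(1-ta))$, so $a$ is dynamical on a sum of copies of $\C$. In Theorem \ref{realize}, the span $c$ is then a finite directed graph, and $[c]$ is a primitive matrix. The cokernels of $1-ta$ and $1-t[c]$ over $\Z[t,t^{-1}]$ are isomorphic. This is equivalent to shift equivalence over $\Z$ \cite[Section 2]{BS}.
\end{proof}

\subsection{Proof of Theorem \ref{A}}
First let $X$ be mixing. By Theorem \ref{necessary} and Lemma \ref{present}(1), $(S,\alpha)$ is presented by a dynamical pair $(D,a)$ with $K_*(D)\subseteq K_*(S)$. Take $c$ from Theorem \ref{realize}, and form $\tilde Y$, $\tilde g$, $L$ and $(B,\beta)$. Proposition \ref{path} gives the stated properties of $\tilde Y$ and $\tilde g$, including those in the torsion-free case.

Polynomially equivalent matrices have isomorphic cones in $KK^\Z$. So $(S,\alpha)$ and $(B,\beta)$ are $KK^\Z$-equivalent, by Proposition \ref{path} and Lemma \ref{present}(2). In particular there is an isomorphism $K_*(S)\cong K_*(B)$ that intertwines $\alpha_*$ and $\beta_*$.

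By Proposition \ref{primitive}, $B\in\mathcal C$, and $\beta$ scales its trace by a number $\lambda'$ that is at least the growth of $c$. This number is an eigenvalue of $\beta_*$. So $\lambda'=\lambda$, by Theorem \ref{realize}(3). Since $\lambda$ is simple, the isomorphism of $K$-groups matches the traces up to a nonzero scalar. After changing its sign if necessary, the scalar is positive. Now (C1) gives (1).

The crossed products $S\rtimes\Z$ and $B\rtimes\Z$ are $KK$-equivalent by descent. Since $B\cong S$ has real rank zero, both are stable Kirchberg algebras by (S1) and (C2). So (2) follows from (C3) and \eqref{eq:CP}. Pimsner's exact sequences \cite{Pim} for $O_E$ in $K$-theory and $K$-homology, together with (S4), give (3).

If $X$ is only irreducible, then it is a union of $n$ cyclically permuted clopen sets, on each of which $\varphi^n$ is mixing \cite{Rue}. So $(S,\alpha)$ is induced from the action of $n\Z$ on the stable algebra of one of them. Take the model for that piece and form $\tilde Y\times\Z/n$. Map each copy to the next by the identity, except that the last is mapped to the first by $\tilde g$, twisted by $L$. The resulting $\Z$-algebra is induced in the same way, so (1) and (2) carry over, and (3) follows as before. \qed

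\section{Hausdorff models and the range of the invariant}\label{sec:Haus}

The stable algebra does not change when $\varphi$ is replaced by a power. This extra freedom allows us to use covering maps of ordinary polyhedra.

\subsection{Covering spans}
A \emph{covering span} is a contracting span between finite polyhedra with path metrics, in which $f$ is a covering map and $L$ is trivial. It acts on cohomology by $f_!\iota^*$. Between connected polyhedra, it acts on $H^0$ by the degree of $f$. Each connected polyhedron is given a base point. The \emph{trivial span} has $f=\id$, and $\iota$ is constant at the base point. It has degree one and acts as zero in positive degrees.

On the circle, let $\sigma_\pm$ be given by $f(z)=z^2$ and $\iota(z)=z^{\pm1}$. It acts on $H^1$ by $\pm1$.

\begin{lemma}\label{moore}
Let $q\geq2$ and $k\in\{2,3\}$. There is a connected $k$-dimensional polyhedron with $H^k=\Z/q$, and a covering span on it that acts as the identity on $H^k$ and as zero on $H^i$ for $0<i<k$.
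\end{lemma}

\begin{proof}
Let $\Theta$ be the graph with two vertices $v_0,v_1$ and $q$ edges of unit length between them. Let $\rho$ permute the edges cyclically. The mapping torus
\[
M_q=\Theta\times\R\big/\bigl((x,s+1)\sim(\rho x,s)\bigr)
\]
has $H^1=\Z$ and $H^2=\Z/q$. The latter is generated by the class of any small disc lying over an open edge, oriented by the direction from $v_0$ to $v_1$ and by $s$.

Let $\Theta'$ be the graph of the cube $\{0,1\}^q$, with $\rho$ permuting the coordinates cyclically. Define a covering $f_0:\Theta'\to\Theta$ by sending the even vertices to $v_0$, the odd ones to $v_1$, and the edges in direction $i$ to the $i$-th edge. Define $\iota_0:\Theta'\to\Theta$ by sending $0$ to $v_0$, the $i$-th unit vector to the midpoint of the $i$-th edge, and all other vertices to $v_1$. Each edge is mapped to the shortest path between the images of its ends. Both maps commute with $\rho$, and $\iota_0$ is $\frac12$-Lipschitz. Put
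\[
N=\Theta'\times\R\big/\bigl((x,s+q+1)\sim(\rho x,s)\bigr),\quad f(x,s)=(f_0x,s),\quad\iota(x,s)=\Bigl(\iota_0x,\frac{s}{q+1}\Bigr).
\]
This is a covering span, since $\rho^{q+1}=\rho$. The preimage under $\iota$ of a small disc over the first half of an edge is a single disc. The map $f$ takes it onto a disc with the same orientation. So the span acts as the identity on $H^2$.

The circle through $v_0$ is a retract of $M_q$ that carries $H^1$. Composing $\sigma_\pm$ with the inclusion and the retraction gives covering spans that act by $\pm1$ on $H^1$ and by zero on $H^2$. Adding suitably many of these gives the required span $c_q$ for $k=2$. Let $d$ be its degree.

For $k=3$ use $M_q\times S^1$. Let $\sigma$ be the union of $\sigma_+$ and enough trivial spans to make the degree divisible by $q$. In positive degrees, $c_q\times\sigma$ acts as the identity on $H^3$, by $d$ on $H^0(M_q)\otimes H^1(S^1)$, and by zero on the other K\"unneth summands. Add $d$ copies of the product of the trivial span and $\sigma_-$.
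\end{proof}

\subsection{Proof of Theorem \ref{B}}
A forward expansive open surjection of a compact metric space is locally expanding for a compatible metric \cite{Red}. Its solenoid is then a Smale space \cite[Section 7.26]{Rue}, which is mixing if the map is. Its stable algebra is the limit $\varinjlim(A,\beta)$ of Subsection \ref{sub:spans}, with $L$ trivial \cite{DGMW,DY}. So (2) implies (1). By (S1) and Theorem \ref{necessary}, (1) implies (3).

Assume (3), with automorphism $\gamma$ and value $\lambda$. Let $G_i$ be the finite torsion subgroup of $K_i(B)$. Then
\[
F_i=K_i(B)/G_i=\varinjlim(\Z^{n_i},a_i)
\]
for integer matrices $a_i$ that induce $\gamma$. A high power of $a_0$ satisfies the hypotheses of Corollary \ref{GSC}. So, after replacing $\gamma$ by a power, we may assume that $a_0$ is primitive. By passing to higher edge graphs, we may take $n_0$ as large as we like.

Let $M$ be a polyhedron with $n_0$ components. They are $n_1$ circles, one polyhedron from Lemma \ref{moore} with $k=2$ for each cyclic summand of $G_0$, one with $k=3$ for each cyclic summand of $G_1$, and some points. On the polyhedra from Lemma \ref{moore}, use the spans given there. Between the circles, use copies of $\sigma_\pm$ so as to induce $a_1^k$ on $H^1$.

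The degrees used so far are $o(\lambda^k)$, while each entry of $a_0^k$ is asymptotic to a positive multiple of $\lambda^k$. For large $k$ we can therefore add trivial spans, at least one for each ordered pair of components, so that the action on $H^0(M)$ is $a_0^k$. Call the resulting span $c$. The limits of $H^0$, $H^1$, $H^2$ and $H^3$ under $c$ are $F_0$, $F_1$, $G_0$ and $G_1$.

By Proposition \ref{path}, the path space $Y$ is compact, has dimension at most three, and carries a forward expansive surjective local homeomorphism $g$. It is metrizable, and it is infinite since $\lambda>1$. To see that $g$ is mixing, let $z\in N_n$. Join $f_n(z)$ to a base point by an arc of bounded length, and lift the arc along the covering $f_n$. Its image under $\iota_n$ has exponentially small diameter. Every base point has a path of length one to every point of $M$. As in the proof of Proposition \ref{primitive}, it follows that some power of $g$ maps any given nonempty open set onto $Y$.

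Let $B'\in\mathcal C$ be the stable algebra of the solenoid of $g$. Since $\dim M\leq3$, the Atiyah--Hirzebruch spectral sequence gives exact sequences
\[
0\to H^{i+2}(M)\to K^i(M)\to H^i(M)\to0\qquad(i=0,1),
\]
natural for pullbacks and transfers. By Proposition \ref{path}, $K_i(B')$ is an extension of $F_i$ by $G_i$. An extension of a torsion-free group by a finite group splits. So there is an isomorphism $K_*(B')\cong K_*(B)$ that induces the identity on $F_0$.

The trace of $B'$ defines an eigenfunctional of $a_0^k$ that is positive on the classes of the components of $M$. It is therefore the Perron eigenfunctional. The trace of $B$ is a nonzero multiple of the same functional. After a change of sign if necessary, (C1) gives $B\cong B'$. This proves (2).

Finally, the construction produces stable algebras with torsion in $K_1$. If $Y$ is a compact metric space of dimension at most two, then $K^1(Y)\cong\check H^1(Y;\Z)$ is torsion-free, and so is every inductive limit of copies of this group. Hence the number three cannot be lowered. \qed

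\subsection{Examples}

\begin{example}
For a hyperbolic automorphism of the two-torus, the stable sets are lines, so \cite{DEGY} does not apply. The stable algebra is a stabilized irrational rotation algebra, with $K_0=K_1=\Z^2$; see \cite[Section 1]{KPW}. By Theorem \ref{A}, this algebra and its Ruelle algebra come from a single untwisted expansive local homeomorphism of a compact, locally Hausdorff space of dimension one.
\end{example}

\begin{example}
Suppose that $X$ is mixing, $K_1(S)=0$, and $K_0(S)$ is torsion-free. Then the complex in Theorem \ref{realize} is a finite set. So a single mixing shift of finite type has the same stable algebra and the same stable Ruelle algebra as $X$. By \eqref{eq:lef} it also has the same zeta function.
\end{example}

\begin{example}
The unstable algebra of $\varphi$ is the stable algebra of $\varphi^{-1}$. By Theorem \ref{B}, the unstable algebra of a mixing Wieler solenoid is therefore the stable algebra of another Wieler solenoid, defined by a local homeomorphism of a compact metric space.
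\end{example}

\begin{thebibliography}{DGMW}

\bibitem[AKM]{AKM} C. Antunes, J. Ko and R. Meyer, \emph{The bicategory of groupoid correspondences}, New York J. Math. 28 (2022).

\bibitem[BBG]{BBG} M. Boyle, J. Buzzi and R. G\'omez, \emph{Almost isomorphism for countable state Markov shifts}, J. Reine Angew. Math. 592 (2006).

\bibitem[BH]{BH} M. Boyle and D. Handelman, \emph{Algebraic shift equivalence and primitive matrices}, Trans. Amer. Math. Soc. 336 (1993).

\bibitem[BS]{BS} M. Boyle and S. Schmieding, \emph{Strong shift equivalence and the Generalized Spectral Conjecture for nonnegative matrices}, Linear Algebra Appl. 498 (2016); arXiv:1501.04697.

\bibitem[DEGY]{DEGY} R. J. Deeley, M. Ery\"uzl\"u, M. Goffeng and A. Yashinski, \emph{Wieler solenoids: non-Hausdorff expansiveness, Cuntz-Pimsner models, and functorial properties}, arXiv preprint, October 2023.

\bibitem[DGMW]{DGMW} R. J. Deeley, M. Goffeng, B. Mesland and M. F. Whittaker, \emph{Wieler solenoids, Cuntz--Pimsner algebras and $K$-theory}, Ergodic Theory Dynam. Systems 38 (2018).

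\bibitem[DGY]{DGY} R. J. Deeley, M. Goffeng and A. Yashinski, \emph{Smale space $C^*$-algebras have nonzero projections}, Proc. Amer. Math. Soc. 148 (2020).

\bibitem[DS]{DS} R. J. Deeley and K. R. Strung, \emph{Nuclear dimension and classification of $C^*$-algebras associated to Smale spaces}, Trans. Amer. Math. Soc. 370 (2018).

\bibitem[DY]{DY} R. J. Deeley and A. Yashinski, \emph{The stable algebra of a Wieler solenoid: inductive limits and $K$-theory}, Ergodic Theory Dynam. Systems 40 (2020).

\bibitem[GLN]{GLN} G. Gong, H. Lin and Z. Niu, \emph{A classification of finite simple amenable $\mathcal Z$-stable $C^*$-algebras, I and II}, C. R. Math. Acad. Sci. Soc. R. Can. 42 (2020).

\bibitem[GJ]{GJ} I. P. Goulden and D. M. Jackson, \emph{An inversion theorem for cluster decompositions of sequences with distinguished subsequences}, J. London Math. Soc. (2) 20 (1979).

\bibitem[IS]{IS} Y. Ishii and J. Smillie, \emph{Homotopy shadowing}, Amer. J. Math. 132 (2010).

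\bibitem[KPW]{KPW} J. Kaminker, I. F. Putnam and M. F. Whittaker, \emph{$K$-theoretic duality for hyperbolic dynamical systems}, J. Reine Angew. Math. 730 (2017).

\bibitem[Kat]{Kat} T. Katsura, \emph{A class of $C^*$-algebras generalizing both graph algebras and homeomorphism $C^*$-algebras I}, Trans. Amer. Math. Soc. 356 (2004).

\bibitem[KOR]{KOR} K. H. Kim, N. S. Ormes and F. W. Roush, \emph{The spectra of nonnegative integer matrices via formal power series}, J. Amer. Math. Soc. 13 (2000).

\bibitem[MN]{MN} R. Meyer and R. Nest, \emph{The Baum--Connes conjecture via localisation of categories}, Topology 45 (2006).

\bibitem[Nek]{Nek} V. Nekrashevych, \emph{Combinatorial models of expanding dynamical systems}, Ergodic Theory Dynam. Systems 34 (2014).

\bibitem[Phi]{Phi} N. C. Phillips, \emph{A classification theorem for nuclear purely infinite simple $C^*$-algebras}, Doc. Math. 5 (2000).

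\bibitem[Pim]{Pim} M. V. Pimsner, \emph{A class of $C^*$-algebras generalizing both Cuntz--Krieger algebras and crossed products by $\Z$}, Fields Inst. Commun. 12 (1997).

\bibitem[PY]{PY} V. Proietti and M. Yamashita, \emph{Homology and $K$-theory of dynamical systems III. Beyond stably disconnected Smale spaces}, arXiv:2207.03118.

\bibitem[Pu1]{PutH} I. F. Putnam, \emph{A homology theory for Smale spaces}, Mem. Amer. Math. Soc. 232 (2014).

\bibitem[Pu2]{PutB} I. F. Putnam, \emph{Binary factors of shifts of finite type}, arXiv:2208.14427.

\bibitem[PS]{PS} I. F. Putnam and J. Spielberg, \emph{The structure of $C^*$-algebras associated with hyperbolic dynamical systems}, J. Funct. Anal. 163 (1999).

\bibitem[Red]{Red} W. L. Reddy, \emph{Expanding maps on compact metric spaces}, Topology Appl. 13 (1982).

\bibitem[R\o r]{Ror} M. R\o rdam, \emph{Classification of certain infinite simple $C^*$-algebras}, J. Funct. Anal. 131 (1995).

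\bibitem[Rue]{Rue} D. Ruelle, \emph{Thermodynamic formalism}, second edition, Cambridge University Press, 2004.

\bibitem[TWW]{TWW} A. Tikuisis, S. White and W. Winter, \emph{Quasidiagonality of nuclear $C^*$-algebras}, Ann. of Math. (2) 185 (2017).

\bibitem[Wei]{Wei} C. A. Weibel, \emph{The $K$-book}, American Mathematical Society, 2013.

\bibitem[Wie]{Wie} S. Wieler, \emph{Smale spaces via inverse limits}, Ergodic Theory Dynam. Systems 34 (2014).

\bibitem[WZ]{WZ} W. Winter and J. Zacharias, \emph{The nuclear dimension of $C^*$-algebras}, Adv. Math. 224 (2010).

\end{thebibliography}

\end{document}
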